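\documentclass[reqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\title{Anosov representations with consecutive roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every cubulated hyperbolic group admits, for every $k$, a $\{1,\dots,k\}$-Anosov representation whose dimension is linear in $k$. In the opposite direction, a $\{1,2\}$-transverse linear group never contains $\Z^2$. This determines which virtually compact special groups can be Anosov, or relatively Anosov, for consecutive roots. We also show that in every dimension a Borel transverse group with connected limit set and a parabolic element is Fuchsian, up to a finite kernel.
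\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Anosov representations \cite{Labourie,GW} extend convex cocompact representations to Lie groups of higher rank. In $\SL(d,\R)$ they come in several types, indexed by the set $\Theta\subset\{1,\dots,d-1\}$ of simple roots at which the singular values have an exponential gap. A representation is \emph{Borel Anosov} if $\Theta$ contains every root. A basic problem is to understand how much each additional root restricts the representation and the group.

\medskip

Davalo \cite{Davalo} showed that one additional root can be very restrictive: a maximal representation into $\Sp(4,\R)$ that is Borel Anosov is Hitchin. His proof relies on the hyperconvexity property $H_k$, which is defined as soon as the three consecutive roots $k-1,k,k+1$ are Anosov. For $k=1$ these are just the roots $1$ and $2$. Property $H_k$ forces the Gromov boundary of the group to embed in a circle \cite{PSW}.

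For general groups, Sambarino asked whether a Borel Anosov group must be virtually free or virtually a surface group. This holds for $d=3,4$ by Canary--Tsouvkas \cite{CT}, for $d\equiv 2 \bmod 4$ by Tsouvkas \cite{Tsouvkas}, and for $d\equiv 2,3,4,5,6\bmod 8$ by Dey \cite{Dey}. These restrictions depend on the dimension. In other dimensions the flag manifold can contain transverse spheres \cite{ER}, and there are non-Hitchin Borel Anosov surface groups in $\SL(6k,\R)$ \cite{YZ}.

\medskip

In this paper we let the dimension vary, assume no hyperconvexity, and ask which groups can have consecutive roots. We call a group \emph{cubulated} if a subgroup of finite index acts properly and cocompactly on a CAT(0) cube complex. Douba--Fl\'echelles--Weisman--Zhu \cite{DFWZ} proved that cubulated hyperbolic groups have $\{1\}$-Anosov representations. We show that one can obtain any number of consecutive roots, and even a fixed proportion of all the roots.

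\begin{thm}\label{thm:cubulated}
Let $\Gamma$ be an infinite cubulated hyperbolic group. There is an integer $n$ such that, for every $k\geq1$, the group $\Gamma$ admits a $\{1,\dots,k\}$-Anosov representation into $\SL^\pm(kn,\R)$.
\end{thm}

Here $\SL^\pm$ is the group of matrices of determinant $\pm1$. The theorem applies to all closed hyperbolic $3$-manifolds and to all hyperbolic right-angled Coxeter groups.

\medskip

The situation is different in the presence of cusps. The natural setting is that of \emph{transverse} subgroups, which include the images of Anosov and of relatively Anosov representations, see Section \ref{sec:prelim}. Every lattice of $\SO(n,1)$ is $\{1\}$-transverse. We prove that a second root bounds the size of the cusps, independently of $d$.

\begin{thm}\label{thm:cusps}
Let $1\leq j\leq d/2$ and let $b\leq d-j$ be an odd positive integer. In a $\{j-1,j,j+b\}$-transverse subgroup of $\SL^\pm(d,\R)$, every finitely generated nilpotent subgroup has Hirsch length at most $b$.

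In particular a $\{k-1,k,k+1\}$-transverse subgroup, for instance a $\{1,2\}$-transverse subgroup, never contains $\Z^2$.
\end{thm}

The bound is attained for $j=1$ by the non-uniform lattices of $\SO(b+1,1)$. Regular copies of $\Z^2$ in $\SL(3,\R)$ were studied by Douba--Tsouvkas \cite{DT}. Together, the two theorems give a classification.

\begin{cor}\label{cor:special}
Let $\Gamma$ be an infinite virtually compact special group. The following are equivalent:
\begin{itemize}
\item[(i)] $\Gamma$ is hyperbolic;
\item[(ii)] for every $k$, $\Gamma$ has a $\{1,\dots,k\}$-Anosov representation;
\item[(iii)] $\Gamma$ has a representation with finite kernel and $\{1,2\}$-transverse image.
\end{itemize}
Likewise, the fundamental group of a hyperbolic $3$-manifold $M$ of finite volume satisfies (ii), or (iii), if and only if $M$ is closed.
\end{cor}

When all the roots are present, even a cusp of rank one is a strong constraint.

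\begin{thm}\label{thm:Borel}
Let $d\geq2$, let $\Gamma\subset\SL^\pm(d,\R)$ be a non-elementary Borel transverse subgroup with limit set $\Lambda$, and let $p\in\Lambda$ be the fixed flag of a parabolic element. Then either $\{p\}$ is a connected component of $\Lambda$, or $\Lambda$ is a circle. In the second case the action on $\Lambda$ is conjugate to that of a discrete subgroup of $\PGL(2,\R)$.
\end{thm}

Hence the relative version of Sambarino's question has a positive answer in every dimension, as soon as some cusp is not a free factor, see Corollary \ref{cor:relative}. We do not settle the question for groups without cusps. The representations of Theorem \ref{thm:cubulated} have a large block in the middle, and are not Borel Anosov in general.

\medskip

The proof of Theorem \ref{thm:cusps} rests on a dichotomy for unipotent one-parameter subgroups, established in Section \ref{sec:unipotent}. Either a certain matrix entry of the generator is non-zero, or a certain minor is a polynomial of odd degree. In a large cusp the entry vanishes in some direction for dimension reasons. The minor cannot have odd degree, because it does not vanish near infinity and the cusp group has only one end. This is done in Section \ref{sec:cusps}.

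In Section \ref{sec:Borel} we use the same dichotomy to show that a parabolic element produces a triple of flags in which two points cannot be exchanged. The idea of exchanging two points of a triple is due to Dey \cite{Dey}. The use of a cusp to detect positivity appears in Lee--Zhang \cite{LZ}, for Fuchsian lattices.

Theorem \ref{thm:cubulated} is proved in Sections \ref{sec:Coxeter} and \ref{sec:cubulated}. We take the direct sum of $k$ nearby members of a family of reflection representations, along which the top singular value increases uniformly. Sums of representations that dominate each other appear in \cite{GGKW}, and monotonicity along such families was discovered by Danciger--Gu\'eritaud--Kassel \cite{DGK}. We derive the estimate we need from a positivity property of the matrix entries.

\section{Anosov representations and transverse subgroups.}
\label{sec:prelim}

We write $\sigma_1(g)\geq\dots\geq\sigma_d(g)$ for the singular values of $g\in\SL^\pm(d,\R)$. Let $\Theta\subset\{1,\dots,d-1\}$ be non-empty. If $0$ or $d$ is listed in $\Theta$ it is ignored. For a group, a gap at $j$ implies a gap at $d-j$, so we always enlarge $\Theta$ to make it invariant under $j\mapsto d-j$.

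Let $\F_\Theta$ be the space of flags $x=(x^j)_{j\in\Theta}$, with the convention $x^0=\{0\}$ and $x^d=\R^d$. For $x\in\F_\Theta$ and $j\in\Theta$ let $v_j(x)$ be a generator of the line $\ext^jx^j$. Let $f_j(x)$ be the linear form on $\ext^j\R^d$ given by the wedge product with $v_{d-j}(x)$. Both are defined up to a scalar. Two flags $x,y$ are \emph{transverse} if $f_j(y)(v_j(x))\neq0$ for all $j\in\Theta$.

\begin{defn}
A sequence $(g_n)$ is \emph{$\Theta$-divergent} if $\sigma_j(g_n)/\sigma_{j+1}(g_n)\to\infty$ for all $j\in\Theta$. It has \emph{poles} $(x,y)\in\F_\Theta^2$ if, for all $j\in\Theta$, every accumulation point of $\ext^jg_n/\|\ext^jg_n\|$ is a multiple of $v_j(x)\otimes f_j(y)$.
\end{defn}

The next lemma is immediate from the singular value decomposition.

\begin{lem}\label{lem:poles}
A sequence is $\Theta$-divergent if and only if each of its subsequences has a subsequence with poles. If $(g_n)$ has poles $(x,y)$, then:
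\begin{itemize}
\item[(i)] $(g_n^{-1})$ has poles $(y,x)$;
\item[(ii)] $g_nz\to x$ for every flag $z$ transverse to $y$;
\item[(iii)] if $c_n\to c$ and $c_n'\to c'$, then $(c_ng_nc_n')$ has poles $(cx,c'^{-1}y)$.
\end{itemize}
\end{lem}

\begin{defn}
Let $\Gamma\subset\SL^\pm(d,\R)$ be a subgroup in which every sequence of distinct elements is $\Theta$-divergent. Its \emph{limit set} $\Lambda(\Gamma)\subset\F_\Theta$ is the set of poles of such sequences. The subgroup is \emph{$\Theta$-transverse} if any two distinct flags of $\Lambda(\Gamma)$ are transverse. It is \emph{Borel transverse} if moreover $\Theta=\{1,\dots,d-1\}$.
\end{defn}

A transverse subgroup is discrete, and acts on its limit set as a convergence group \cite{KLP,CZZ}. It is \emph{non-elementary} if the limit set has at least three points. In that case $\Gamma$ contains a non-abelian free group, $\Lambda(\Gamma)$ is perfect, and every subgroup of finite index acts minimally on $\Lambda(\Gamma)$. An element $g$ of infinite order is \emph{parabolic} if $\Lambda(\langle g\rangle)$ is a single flag.

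\begin{defn}[\cite{KLP,BPS}]
A representation $\rho$ of a finitely generated group $\Gamma$ is \emph{$\Theta$-Anosov} if there are $c,C>0$ such that, for all $j\in\Theta$ and all $\gamma\in\Gamma$ with word length $|\gamma|$:
$$\log\sigma_j(\rho(\gamma))-\log\sigma_{j+1}(\rho(\gamma))\geq c|\gamma|-C.$$
\end{defn}

Such a representation has finite kernel and $\Theta$-transverse image. The condition is open, and the constants $c,C$ can be chosen locally uniformly \cite{BPS}. It can be checked on a subgroup of finite index.

A relatively hyperbolic group, with finitely generated infinite peripheral subgroups, is \emph{relatively $\Theta$-Anosov} if it is $\Theta$-transverse and its limit set is equivariantly homeomorphic to its Bowditch boundary. The peripheral subgroups are then virtually nilpotent \cite{KL,ZZ}.

\begin{lem}\label{lem:elementary}
Let $\Delta$ be a $\Theta$-transverse subgroup.
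\begin{itemize}
\item[(i)] If $\Lambda(\Delta)$ has exactly two points, then $\Delta$ is virtually cyclic.
\item[(ii)] If $\Lambda(\Delta)$ is a single point, then all the eigenvalues of all the elements of $\Delta$ have modulus $1$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $j\in\Theta$. For (i) we may assume that $\Delta$ fixes both limit flags $x$ and $y$. By Lemma \ref{lem:poles}(ii), no sequence in $\Delta$ has poles $(x,x)$ or $(y,y)$. Let $\chi$ be the character by which $\Delta$ acts on $v_j(x)$. Since $f_j(y)(v_j(x))\neq0$, we have $|\chi|\to\infty$ along sequences with poles $(x,y)$. Taking inverses, $|\chi|\to0$ along sequences with poles $(y,x)$. Hence $\log|\chi|:\Delta\to\R$ is a proper homomorphism, and $\Delta$ is virtually cyclic.

For (ii) let $p$ be the limit flag and let $g\in\Delta$ have infinite order. Both $(g^n)$ and $(g^{-n})$ have poles $(p,p)$. So $v_j(p)$ lies in the sum of the generalized eigenspaces of $\ext^jg$ of largest modulus, and also in the sum of those of smallest modulus. Therefore all the eigenvalues of $\ext^jg$ have the same modulus. As $0<j<d$, the same holds for $g$.
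\end{proof}

\section{Unipotent subgroups and parity.}
\label{sec:unipotent}

Let $X$ be a non-zero nilpotent endomorphism of $\R^d$. Complete it to an $\mathfrak{sl}_2$-triple with semisimple element $H$, so that $[H,X]=2X$. The eigenvalues $w_1\geq\dots\geq w_d$ of $H$ are integers, symmetric about $0$. We call them the \emph{weights} of $X$, and write $V_w$ for the eigenspaces. Recall that $X:V_{w-2}\to V_w$ is surjective for $w\geq1$.

\begin{lem}\label{lem:weights}
As $t\to\pm\infty$, the singular value $\sigma_j(e^{tX})$ is comparable to $|t|^{w_j}$. In particular $e^{tX}$ is $\Theta$-divergent if and only if $w_j>w_{j+1}$ for all $j\in\Theta$. In that case it has poles $(p,p)$, where $p^j=\bigoplus_{w\geq w_j}V_w$.
\end{lem}

\begin{proof}
In $\SL(2,\R)$ we can write
$$\begin{pmatrix}1&t\\0&1\end{pmatrix}=k_t\begin{pmatrix}\lambda_t&0\\0&\lambda_t^{-1}\end{pmatrix}k_t',$$
where $\lambda_t/|t|\to1$ and $k_t,k'_t$ are rotations with $k_t\to\mathrm{Id}$. The image of the diagonal matrix in $\SL(d,\R)$ is $\lambda_t^H$, which gives the singular values. By Lemma \ref{lem:poles}(iii) the first pole is $p$ in both directions. So is the second one, because the inverse of $e^{tX}$ is $e^{-tX}$.
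\end{proof}

Let $p\in\F_\Theta$ and fix a flag $y$ transverse to $p$. For $g$ unipotent and $j\in\Theta$ we consider the minor
$$D_j(g)=f_j(y)\big(\ext^jg\cdot v_j(y)\big),$$
and we set $D_0=D_d=1$.

\begin{lem}\label{lem:minors}
If $(g_n)$ has poles $(p,p)$, then $D_j(g_n)\neq0$ for $n$ large. If $e^{tX}$ has poles $(p,p)$, then $t\mapsto D_j(e^{tX})$ is a polynomial of degree $w_1+\dots+w_j$.
\end{lem}

\begin{proof}
The cases $j=0,d$ are clear. For $j\in\Theta$, every accumulation point of $D_j(g_n)/\|\ext^jg_n\|$ is a non-zero multiple of $f_j(y)(v_j(p))\,f_j(p)(v_j(y))$. This number is non-zero by transversality. Hence $|D_j(g_n)|$ is comparable to $\|\ext^jg_n\|=\sigma_1(g_n)\cdots\sigma_j(g_n)$ for $n$ large, and we conclude with Lemma \ref{lem:weights}.
\end{proof}

We can now state the dichotomy.

\begin{prop}\label{prop:dichotomy}
Let $1\leq j\leq d/2$, let $b$ be odd, and suppose that $j-1$, $j$ and $j+b$ belong to $\Theta\cup\{0,d\}$. If $e^{tX}$ has poles $(p,p)$, then one of the following holds:
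\begin{itemize}
\item[(i)] $p^j\subset X(p^{j+b})+p^{j-1}$;
\item[(ii)] the polynomial $t\mapsto D_{j-1}(e^{tX})D_{j+b}(e^{tX})$ has odd degree.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{lem:weights} we have $p^j=p^{j-1}\oplus V_{w_j}$, and $p^{j+b}$ is a sum of weight spaces. Moreover $w_j>w_{j+1}\geq w_{d+1-j}=-w_j$, so $w_j\geq1$. Hence $X$ maps $V_{w_j-2}$ onto $V_{w_j}$. If $V_{w_j-2}\subset p^{j+b}$ we obtain (i).

Otherwise $w_{j+1}=\dots=w_{j+b}=w_j-1$. By Lemma \ref{lem:minors} the degree of the polynomial in (ii) is
$$2(w_1+\dots+w_{j-1})+(b+1)w_j-b.$$
This number is odd because $b$ is odd.
\end{proof}

\section{The size of the cusps.}
\label{sec:cusps}

We first replace a nilpotent subgroup by a connected unipotent group.

\begin{lem}\label{lem:hull}
Let $\Delta$ be a finitely generated nilpotent $\Theta$-transverse subgroup of Hirsch length $m\geq2$. There are a flag $p\in\F_\Theta$ and a connected unipotent group $U$ of dimension $m$ fixing $p$, such that every sequence going to infinity in $U$ has poles $(p,p)$.
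\end{lem}

\begin{proof}
The group $\Delta$ contains no non-abelian free group and is not virtually cyclic. By Lemma \ref{lem:elementary} its limit set is a single flag $p$, and all its eigenvalues have modulus $1$.

Pass to a torsion-free subgroup of finite index whose Zariski closure $Z$ is Zariski connected. The group $Z$ is nilpotent and fixes $p$. It is therefore the direct product of an algebraic torus and of a unipotent group $U$, the two projections being given by the Jordan decomposition.

The semisimple parts of the elements of $\Delta$ commute and have eigenvalues of modulus $1$, so they lie in a compact subgroup of $Z$. Since $\Delta$ is discrete and torsion-free, its projection to $U$ is injective with discrete image. This image is Zariski dense in $U$. Hence it is a cocompact lattice, and $\dim U=m$ \cite[Chapter II]{Raghunathan}.

Consequently a sequence going to infinity in $U$ can be written $c_n\delta_n$, where $\delta_n$ goes to infinity in $\Delta$ and $c_n$ stays in a compact subset of $Z$. The sequence $(\delta_n)$ has poles $(p,p)$, and so does $(c_n\delta_n)$ by Lemma \ref{lem:poles}(iii).
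\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cusps}]
Suppose that there is a finitely generated nilpotent subgroup of Hirsch length $m>b$. Then $m\geq2$. Let $U$ and $p$ be given by Lemma \ref{lem:hull}, and let $\mathfrak u$ be the Lie algebra of $U$.

Choose a linear form $\ell$ on $p^{j+b}$ that vanishes on $p^{j-1}$ but not on $p^j$. An element $X\in\mathfrak u$ is nilpotent and preserves $p$, so it maps $p^j$ into $p^{j-1}$. We obtain a linear map
$$\mathfrak u\to(p^{j+b}/p^j)^*,\qquad X\mapsto\ell\circ X.$$
Since $m>b$, its kernel contains some $X\neq0$. For this $X$ the space $X(p^{j+b})+p^{j-1}$ lies in the kernel of $\ell$, so it does not contain $p^j$. By Proposition \ref{prop:dichotomy}, the function $D=D_{j-1}D_{j+b}$ takes opposite signs at $e^{tX}$ and $e^{-tX}$ for all large $t$.

On the other hand, by Lemma \ref{lem:minors}, the function $D\circ\exp$ does not vanish outside some ball of $\mathfrak u$. The complement of this ball is connected because $m\geq2$. So $D\circ\exp$ has constant sign there, which is a contradiction.

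For the last statement take $b=1$, and take $j=k$ or $j=d-k$ so that $j\leq d/2$.
\end{proof}

\begin{cor}
A relatively $\{k-1,k,k+1\}$-Anosov group has virtually cyclic peripheral subgroups, and hence is hyperbolic.
\end{cor}

\begin{proof}
The peripheral subgroups are virtually nilpotent of Hirsch length $1$. A group that is hyperbolic relative to hyperbolic subgroups is hyperbolic \cite{Osin}.
\end{proof}

\begin{rem}
Two consecutive roots other than $\{1,2\}$ and $\{d-2,d-1\}$ do not suffice in general. Acting on $\mathbb{C}^2\oplus\R\simeq\R^5$, a non-uniform lattice of $\SL(2,\mathbb{C})$ is $\{2,3\}$-transverse, and it contains $\Z^2$.
\end{rem}

\section{Borel transverse groups with a cusp.}
\label{sec:Borel}

In this section $\Theta=\{1,\dots,d-1\}$. For a flag $q$, let $\T_q$ be the space of pairs $(x,x')$ such that $q,x,x'$ are pairwise transverse.

\begin{defn}
A pairwise transverse triple $(q,x,x')$ is \emph{reversible} if $(x,x')$ and $(x',x)$ lie in the same connected component of $\T_q$.
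\end{defn}

This property is invariant under $\SL^\pm(d,\R)$. It is also locally constant in the triple. Indeed $\T_q$ is a manifold, and a flag close to $q$ can be moved to $q$ by an element close to the identity.

\begin{prop}\label{prop:irreversible}
Let $u=e^X$ be a unipotent element whose powers have poles $(p,p)$, and let $y$ be transverse to $p$. For $n$ large, the triple $(p,y,u^ny)$ is pairwise transverse and not reversible.
\end{prop}

\begin{proof}
Transversality follows from Lemma \ref{lem:minors}. By Lemma \ref{lem:weights} the weights of $X$ are distinct. Two consecutive weights differ by $1$ or $2$, since the weights of the largest Jordan block are $w_1,w_1-2,\dots,-w_1$.

\medskip

Suppose first that some weight difference $w_k-w_{k+1}$ equals $1$. Then $w_k$ or $w_{k+1}$ is odd, so for some $j\in\Theta$ the polynomial $D_j(e^{tX})$ has odd degree. For $x$ transverse to $p$, normalize $v_j(x)$ and $f_j(x)$ by
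$$f_j(p)(v_j(x))=f_j(x)(v_j(p))=1.$$
The function $(x,x')\mapsto f_j(x)(v_j(x'))$ is continuous and does not vanish on $\T_p$. It is invariant under $u$, because $u$ fixes $v_j(p)$ and $f_j(p)$. Its values at $(y,u^ny)$ and $(u^ny,y)$ are therefore $D_j(u^n)$ and $D_j(u^{-n})$. These have opposite signs for $n$ large, so the triple is not reversible.

\medskip

Suppose now that all the differences equal $2$, so that $X$ has a single Jordan block. Choose a basis with $e_i\in V_{w_i}$ and $Xe_{i+1}=e_i$. Let $y_0$ be the flag defined by $e_d,e_{d-1},\dots,e_1$, and let $a_n=n^{H/2}$. The element $a_n$ fixes $p$, and $a_n^{-1}u^na_n=u$. Moreover $(a_n^{-1})$ has poles $(y_0,p)$, so $a_n^{-1}y\to y_0$. Hence
$$a_n^{-1}\cdot(p,y,u^ny)\longrightarrow(p,y_0,uy_0).$$
It suffices to show that this limit is pairwise transverse and not reversible.

Let $N$ be the group of unipotent upper triangular matrices, and let $\Omega$ be the set of $g\in N$ such that $gy_0$ is transverse to $y_0$. The group $N$ acts simply transitively on the flags transverse to $p$. So we have a continuous map
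$$\T_p\to\Omega,\qquad(gy_0,g'y_0)\mapsto g^{-1}g',$$
under which the exchange of the two flags becomes the inversion. The totally positive elements of $N$ form a connected component of $\Omega$, which contains $e^X$ \cite[Propositions 5.9 and 8.14]{Lusztig}. This component does not contain $e^{-X}$, which has negative entries.
\end{proof}

We will combine this with a consequence of a theorem of Eilenberg.

\begin{lem}\label{lem:Eilenberg}
Let $Z$ be a connected, locally compact, separable metric space. If the space of ordered pairs of distinct points of $Z$ is disconnected, then $Z$ is homeomorphic to an interval of $\R$.
\end{lem}

\begin{proof}
By \cite[Theorem I]{Eilenberg}, a connected space with this property admits a linear order whose open intervals are open. Each closed interval is a retract of $Z$. So all intervals are connected.

Let $B$ be a compact neighbourhood of a point $z$. The frontier of $B$ is compact, hence closed in the order topology. So there is an open interval $I$ containing $z$ and disjoint from this frontier. Since $I$ is connected, $I\subset B$. Thus the topology of $Z$ is the order topology. A connected separable linearly ordered space is homeomorphic to an interval.
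\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Borel}]
The parabolic element fixes the full flag $p$, so its eigenvalues are real. By Lemma \ref{lem:elementary} they equal $\pm1$, and its square $u$ is unipotent. Let $C$ be the connected component of $p$ in $\Lambda$. It is preserved by $u$.

Assume that $C$ contains a flag $y\neq p$. By Proposition \ref{prop:irreversible} we can fix $n$ such that $(q,y,u^ny)$ is pairwise transverse and not reversible for every $q$ close enough to $p$. For such a flag $q\in\Lambda$, let $Z\subset\Lambda\setminus\{q\}$ be a connected locally compact set containing $y$ and $u^ny$. The pairs of distinct points of $Z$ lie in $\T_q$, and they meet two components of $\T_q$. By Lemma \ref{lem:Eilenberg}, any such $Z$ is an interval.

\medskip

We first show that $C=\Lambda$. If not, $C$ has empty interior in $\Lambda$. Indeed, otherwise finitely many translates of $C$ would cover $\Lambda$ by minimality. A subgroup of finite index would then preserve $C$, although it acts minimally on $\Lambda$. So we can take $q\notin C$ and $Z=C$, and $C$ is a compact arc. Then $u^2$ fixes its two endpoints. This is impossible, since $u^{2m}x\to p$ for every $x\in\Lambda$.

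\medskip

Hence $\Lambda$ is a continuum. It has a point that does not disconnect it, and by minimality such points are dense. Choose one of them for $q$, and take $Z=\Lambda\setminus\{q\}$. Then $\Lambda$ is the one-point compactification of a non-compact interval, so it is a circle or an arc. The endpoints of an arc would form an invariant set. So $\Lambda$ is a circle. The last statement is the convergence group theorem \cite{Tukia,Gabai,CJ}.
\end{proof}

\begin{cor}\label{cor:relative}
Let $\Gamma$ be a torsion-free, non-elementary, relatively Borel Anosov subgroup of $\SL^\pm(d,\R)$ with at least one peripheral subgroup. Then one of the following holds:
\begin{itemize}
\item[(i)] $\Gamma$ is isomorphic to a non-uniform lattice of $\PGL(2,\R)$, and its peripheral subgroups are the cusp subgroups;
\item[(ii)] every peripheral subgroup is an infinite cyclic free factor of $\Gamma$.
\end{itemize}
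\end{cor}

\begin{proof}
The peripheral subgroups are infinite cyclic by Theorem \ref{thm:cusps}. If $\Lambda$ is a circle, the action is conjugate to a geometrically finite Fuchsian action with full limit set, which gives (i).

Otherwise, by Theorem \ref{thm:Borel}, each parabolic point is a component of $\Lambda$. Decompose $\Gamma$ as a free product relative to its peripheral subgroups, with relatively indecomposable factors. A factor that strictly contains a peripheral subgroup has a connected limit set with more than one point \cite[Section 10]{Bowditch}. This limit set contains a parabolic point, so there is no such factor. This gives (ii).
\end{proof}

When $d$ is even, a nilpotent element with distinct weights has a single Jordan block. In case (i) the representation is then a cusped Hitchin representation, by \cite{LZ}.

\section{Growth of reflection representations.}
\label{sec:Coxeter}

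Let $W$ be a right-angled Coxeter group with finite generating set $S$, and write $|w|_S$ for the word length. For $x>0$ define linear forms $\alpha_s$ on $\R^S$ by
$$\alpha_s(e_{s'})=\begin{cases}2&\text{if }s'=s,\\0&\text{if }s'\neq s\text{ commutes with }s,\\-(2+x)&\text{otherwise.}\end{cases}$$
The matrix of these numbers is the \emph{Cartan matrix}. The reflections $\rho_x(s)v=v-\alpha_s(v)e_s$ define a representation $\rho_x:W\to\SL^\pm(\R^S)$. Let $P_w(x)$ be the sum of the absolute values of the entries of $\rho_x(w)$.

\begin{lem}\label{lem:positive}
For all $w\in W$, the function $P_w$ is a polynomial with coefficients in $\N$.
\end{lem}

\begin{proof}
We show that $\rho_x(w)e_s$ has coordinates in $\N[x]$ whenever $|ws|_S>|w|_S$. This is enough, since $\rho_x(w)e_s=-\rho_x(ws)e_s$. We follow the usual induction on $|w|_S$ for the positivity of roots \cite[Section 5.4]{Humphreys}.

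The case $w=1$ is clear. Otherwise choose $s'$ with $|ws'|_S<|w|_S$. Write $w=vv'$, where $v'\in\langle s,s'\rangle$ and $v$ is the shortest element of $w\langle s,s'\rangle$. Then $v$ is shorter than $w$, $vs$ and $vs'$, and $|v's|_S>|v'|_S$. By induction $\rho_x(v)e_s$ and $\rho_x(v)e_{s'}$ have coordinates in $\N[x]$.

If $s$ and $s'$ commute, then $\rho_x(v')e_s=e_s$. If not, $\rho_x(v')e_s$ is a combination of $e_s$ and $e_{s'}$ whose coefficients are two consecutive terms of the sequence
$$c_0=0,\qquad c_1=1,\qquad c_{m+1}=(2+x)c_m-c_{m-1}.$$
The relation $c_{m+1}-c_m=xc_m+(c_m-c_{m-1})$ shows that all the $c_m$ lie in $\N[x]$.
\end{proof}

\begin{lem}\label{lem:degree}
For all $w\in W$ we have $|w|_S/|S|-1\leq\deg P_w\leq|w|_S$.
\end{lem}

\begin{proof}
The upper bound and the case $w=1$ are clear. Let $w=s_1\cdots s_n$ be a reduced word. Call \emph{chain} an increasing sequence of positions in which consecutive letters do not commute. The \emph{height} of a position is the largest number of steps of a chain ending there. Let $L$ be the largest height.

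In a reduced word, two equal letters are separated by a letter that does not commute with them. So positions carrying the same letter have different heights, and $n\leq|S|(L+1)$. A position of height $L$ commutes with all the later letters. Moving it to the end of the word, we may assume that $n$ has height $L$.

Expanding the product of the reflections gives
$$-\rho_x(w)e_{s_n}=\rho_x(s_1\cdots s_{n-1})e_{s_n}=\sum_{i_1<\dots<i_m=n}\Big(\prod_{l=1}^{m-1}-\alpha_{s_{i_l}}(e_{s_{i_{l+1}}})\Big)e_{s_{i_1}}.$$
In a non-zero term, each factor equals $2+x$ or $-2$. A factor $-2$ comes from two equal letters, between which we can insert a letter that does not commute with them. Doing so for all such factors turns the sequence into a chain ending at $n$. Hence a term with a factor $-2$ has degree less than $L$.

The terms of degree $L$ therefore come from chains, and their leading coefficients are all equal to $1$. So they do not cancel, and $\deg P_w\geq L\geq n/|S|-1$.
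\end{proof}

These two lemmas imply that the top singular value increases uniformly with the parameter.

\begin{prop}\label{prop:monotone}
Let $F_w(\tau)=\log P_w(e^\tau)$ and $\tau_0=2|S|\log4$. For all $w\in W$ and all $\tau_0\leq\tau\leq\tau'$:
$$(\tau'-\tau)\Big(\frac{|w|_S}{2|S|}-2\Big)\leq F_w(\tau')-F_w(\tau)\leq(\tau'-\tau)|w|_S.$$
Moreover $|F_w(\tau)-\log\sigma_1(\rho_{e^\tau}(w))|\leq2\log|S|$.
\end{prop}

\begin{proof}
The coefficients of $P_w$ are non-negative. So $F_w$ is convex, and $F'_w\leq\deg P_w\leq|w|_S$. The leading coefficient is a positive integer, so $F_w(\tau)\geq\tau\deg P_w$. For $x=1$ each reflection has norm at most $4$ as an operator on $\ell^1(S)$, so $F_w(0)\leq|w|_S\log4+\log|S|$. By convexity and Lemma \ref{lem:degree}, for $\tau\geq\tau_0$:
$$F_w'(\tau)\geq\frac{F_w(\tau)-F_w(0)}{\tau}\geq\frac{|w|_S}{|S|}-1-\frac{|w|_S\log4+\log|S|}{\tau}\geq\frac{|w|_S}{2|S|}-2.$$
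The last statement holds because $\sigma_1$ lies between the largest absolute value of an entry and the sum of these absolute values.
\end{proof}

\section{Cubulated hyperbolic groups.}
\label{sec:cubulated}

We use two known results. The first is due to Agol and Haglund--Wise.

\begin{thm}[\cite{Agol,HW}]\label{thm:Agol}
A cubulated hyperbolic group has a subgroup of finite index that embeds in a right-angled Coxeter group as a quasiconvex subgroup, with respect to the standard generators.
\end{thm}

Such a subgroup is undistorted. The second result is due to Douba--Fl\'echelles--Weisman--Zhu, and we state it for the family of Section \ref{sec:Coxeter}.

\begin{thm}[\cite{DFWZ}]\label{thm:DFWZ}
Let $\Gamma'$ be a hyperbolic quasiconvex subgroup of $W$. If all the principal minors of the Cartan matrix of $\rho_x$ are non-zero, then the restriction of $\rho_x$ to $\Gamma'$ is $\{1\}$-Anosov.
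\end{thm}

The principal minors are polynomials in $x$ that do not vanish at $x=-2$. So the hypothesis holds for all but finitely many $x>0$.

\begin{proof}[Proof of Theorem \ref{thm:cubulated}]
Let $\Gamma'\subset W$ be given by Theorem \ref{thm:Agol}. We may assume that $\Gamma'$ is normal in $\Gamma$. By Theorem \ref{thm:DFWZ} and the stability of Anosov representations, there is a bounded open interval $J\subset(\tau_0,\infty)$ such that the representations $\rho_{e^\tau}|_{\Gamma'}$, for $\tau\in J$, are $\{1\}$-Anosov with the same constants.

Let $g_1,\dots,g_m$ be representatives of $\Gamma/\Gamma'$, and let $n=|S|^m$. Let $\eta_\tau:\Gamma\to\SL^\pm(n,\R)$ be obtained from $\rho_{e^\tau}|_{\Gamma'}$ by tensor induction. For $\gamma\in\Gamma'$ we have
$$\eta_\tau(\gamma)=\bigotimes_{i=1}^m\rho_{e^\tau}(g_i^{-1}\gamma g_i).$$
For a tensor product, $\sigma_1$ is the product of the $\sigma_1$ of the factors, and $\sigma_1/\sigma_2$ is the smallest of their ratios $\sigma_1/\sigma_2$. Moreover each $|g_i^{-1}\gamma g_i|_S$ is comparable to the word length $|\gamma|$.

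Set $L_\tau(\gamma)=\log\sigma_1(\eta_\tau(\gamma))$. By the choice of $J$ and by Proposition \ref{prop:monotone}, there are $c,C>0$ such that, for all $\gamma\in\Gamma'$ and all $\tau\leq\tau'$ in $J$:
\begin{gather}
\log\sigma_2(\eta_\tau(\gamma))\leq L_\tau(\gamma)-c|\gamma|+C,\label{eq:gap}\\
c(\tau'-\tau)|\gamma|-C\leq L_{\tau'}(\gamma)-L_\tau(\gamma)\leq C(\tau'-\tau)|\gamma|+C.\label{eq:mono}
\end{gather}

Choose $\tau_1>\dots>\tau_k$ in $J$ with $C(\tau_1-\tau_k)\leq c/2$, and consider
$$\eta=\eta_{\tau_1}\oplus\dots\oplus\eta_{\tau_k}:\Gamma\to\SL^\pm(kn,\R).$$
By the first inequality in \eqref{eq:mono}, each difference $L_{\tau_i}(\gamma)-L_{\tau_{i+1}}(\gamma)$ grows at least linearly in $|\gamma|$. By \eqref{eq:gap} and the second inequality in \eqref{eq:mono}, for every $i$:
$$\log\sigma_2(\eta_{\tau_i}(\gamma))\leq L_{\tau_k}(\gamma)-\frac c2|\gamma|+2C.$$
Hence, for $|\gamma|$ large, the $k$ largest singular values of $\eta(\gamma)$ are $e^{L_{\tau_1}(\gamma)},\dots,e^{L_{\tau_k}(\gamma)}$, and each of them is exponentially larger than the next singular value. So $\eta$ is $\{1,\dots,k\}$-Anosov on $\Gamma'$, and therefore on $\Gamma$.
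\end{proof}

\begin{rem}
Theorem \ref{thm:cubulated} does not hold for all groups with a $\{1\}$-Anosov representation. Let $\Gamma$ be a uniform lattice of $\Sp(n,1)$ with $n\geq2$. By superrigidity \cite{Corlette}, a linear representation of $\Gamma$ is virtually the product of a representation of $\Sp(n,1)$ and of a commuting bounded representation. The restricted weights are integer multiples of the short restricted root $\alpha$. If the highest weight is non-zero and has multiplicity $1$, then no non-zero element of the root space of $-\alpha$ kills the highest weight vector. So the next weight has multiplicity at least $4n-4$, and $\Gamma$ has no $\{1,2\}$-Anosov representation.
\end{rem}

We can now conclude with the classification.

\begin{proof}[Proof of Corollary \ref{cor:special}]
A virtually compact special group is cubulated, so (i) implies (ii) by Theorem \ref{thm:cubulated}. Anosov representations have finite kernel and transverse image, so (ii) implies (iii). If (iii) holds, then $\Gamma$ does not contain $\Z^2$ by Theorem \ref{thm:cusps}. A virtually compact special group without $\Z^2$ is hyperbolic \cite{CH,Genevois}, which gives (i).

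Finally let $M$ be a hyperbolic $3$-manifold of finite volume. If $M$ is closed, then $\pi_1(M)$ is hyperbolic and cubulated \cite{KM,BW}, and Theorem \ref{thm:cubulated} applies. Otherwise $\pi_1(M)$ contains $\Z^2$, and Theorem \ref{thm:cusps} applies.
\end{proof}

\end{document}
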